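# The Magnetization Law of the Critical Quantum Ising Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of the total magnetization in the ground state of the critical quantum Ising chain on a ring. Its Laplace transform is a ratio of spectral determinants of the planar oscillator $-\nabla^2+|x|^{14}$. This proves a prediction made by Lamacraft and Fendley in 2008. We deduce an exact equivalent for the tails of the density and a quantization rule for the Lee–Yang zeros. We also compute, uniformly in the volume, the amplitude of the critical isotherm $h^{1/7}$ of the Ising model with a magnetic field on a line.

## 1 Introduction

The critical quantum Ising chain on the ring $\mathbb Z/N\mathbb Z$ has the Hamiltonian
$$
\mathbf H_N=-\sum_{j=1}^N\sigma^z_j\sigma^z_{j+1}-\sum_{j=1}^N\sigma^x_j ,
$$
where $\sigma_j^x,\sigma_j^y,\sigma_j^z$ are the Pauli matrices acting on the $j$-th factor of $(\mathbb C^2)^{\otimes N}$. It is diagonalized by free fermions [LSM61, Pfe70]. The order parameter $M_N=\sum_j\sigma^z_j$ is not quadratic in these fermions, so its distribution cannot be read from the diagonalization. It fluctuates on the scale $N^{7/8}$, and its rescaled law is a basic universal quantity of the critical point.

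This law was computed numerically in [ERW03]. Lamacraft and Fendley [LF08] then argued in the continuum field theory that its Laplace transform is the partition function of an anisotropic Kondo model. They evaluated it through the integrable structure of that model [FLS95, FS95, BLZ99] and its correspondence with ordinary differential equations [DT99, BLZ01].

On the rigorous side, the closest results concern the magnetization of a two-dimensional window in the planar model. Camia, Garban and Newman [CGN16] proved that its limit has an entire density and tails $\exp(-(c+o(1))x^{16})$. These tails were recently refined to an equivalent of the density [Den26]. Neither work identifies the law or proves a closed form for $c$.

In this paper, we prove the ground state formula of [LF08] starting from the lattice Hamiltonian. We also obtain the exact prefactor of the tails. We then go beyond the finite-size scaling window and treat all fields $N^{-7/8}\ll h\ll1$ and all deviations $N^{7/8}\ll M_N\ll N$.

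Four identities in the proof come from the physics literature:

- the product formula for aligned spins, due to Kadanoff and Ceva [KC71];
- a functional relation between two Coulomb gases [FS95, BLZ99];
- a Jack polynomial expansion [FLS95];
- the identification of a Coulomb gas with a spectral determinant [DT99, BLZ01].

We prove each in the form that we need. For the last one, we compare two power series directly, so no assumption on the zeros or the growth of the partition function is required.

Section 2 fixes notation and Section 3 states the results. Section 4 computes the spin correlations with order-disorder operators, and Section 5 solves the resulting Coulomb gas. The theorems are derived in Section 6. The appendix contains the asymptotic analysis of the oscillator.

## 2 The quantum Ising chain

### 2.1 The ground state measure

By the Perron–Frobenius theorem, $\mathbf H_N$ has a unique normalized ground state $\Psi_N$ with positive coordinates in the $\sigma^z$ basis. We set $\mathbb P_N(\sigma)=\Psi_N(\sigma)^2$ for $\sigma\in\{\pm1\}^N$, and view $M_N=\sigma_1+\dots+\sigma_N$ as a random variable. The measure $\mathbb P_N$ is invariant under rotations and under the global spin flip. We write $\mathbb P_\infty$ for its local limit on $\{\pm1\}^{\mathbb Z}$.

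We use the classical asymptotics [Wu66, Pfe70] (see also [LM21])
$$
\mathbb E_\infty[\sigma_0\sigma_r]\sim A\,r^{-1/4},\qquad A=2^{1/12}e^{3\zeta'(-1)}. \tag{2.1}
$$
It is also classical that $\mathbb P_\infty$ is the law of the diagonal spins $(\sigma_{(j,j)})_{j\in\mathbb Z}$ of the critical Ising model on $\mathbb Z^2$ [SM72]. This fact is only needed for our statements on the planar model.

### 2.2 Lee–Yang zeros

By the Trotter formula, $\mathbb P_N$ is a limit of one-row marginals of classical Ising ferromagnets. By the Lee–Yang theorem [LY52] and Hurwitz's theorem, the zeros of $h\mapsto\mathbb E_N[e^{hM_N}]$ are therefore purely imaginary. We denote them by $\pm i\theta_{k,N}$, with $0<\theta_{1,N}\le\theta_{2,N}\le\cdots$. Hadamard's factorization gives
$$
\big|\mathbb E_N[e^{hM_N}]\big|=\prod_k\Big|1+\frac{h^2}{\theta_{k,N}^2}\Big|\le\exp\big(\tfrac12|h|^2\,\mathbb E_N[M_N^2]\big). \tag{2.2}
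$$

### 2.3 The oscillator

Let $0<E_1<E_2<\cdots$ be the eigenvalues of $-\nabla^2+|x|^{14}$ on the radial functions of $L^2(\mathbb R^2)$. Its spectral determinant is
$$
D(E)=\prod_{k\ge1}\Big(1-\frac E{E_k}\Big).
$$
The convergence of this product is part of Proposition A.1. We write $\psi(r,E)$ for the solution of
$$
\psi''+\tfrac1r\psi'=(r^{14}-E)\psi \tag{2.3}
$$
which is regular at the origin and equals $1$ there. In particular, $\psi(r,0)$ is the modified Bessel function $I_0(r^8/8)$.

## 3 Results

We set $\omega=e^{i\pi/4}$ and introduce the constants
$$
\alpha=\frac{32\,\Gamma(7/8)^2}{\pi^2},\qquad b=(\alpha A)^{1/2}(2\pi)^{1/8},\qquad
\beta=\sqrt\pi\,\tan\frac\pi{14}\,\frac{\Gamma(15/14)}{\Gamma(11/7)},\qquad \gamma=\frac18\Big(\frac7{8\beta}\Big)^7 .
$$
Numerically, $b\approx1.983$, $\beta\approx0.4377$ and $\gamma\approx15.96$. Our first theorem identifies the limit law.

**Theorem 3.1.** *Under $\mathbb P_N$, the variable $M_N/(bN^{7/8})$ converges in law to a random variable $X$ with Laplace transform*
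$$
Z(h):=\mathbb E[e^{hX}]=\frac{D(\omega h^2)+D(\bar\omega h^2)}{2D(h^2)},\qquad h\in\mathbb C. \tag{3.1}
$$
*The singularities of the right-hand side are removable, and the Laplace transforms converge locally uniformly on $\mathbb C$.*

The next two theorems describe this law.

**Theorem 3.2.** *One has $Z(h)\sim\frac12\exp(\beta h^{8/7})$ as $h\to+\infty$. The variable $X$ has a density $f$ which extends to an entire function, and*
$$
f(x)\sim\sqrt{7\gamma/\pi}\;|x|^3\,e^{-\gamma x^8},\qquad x\to\pm\infty .
$$

The factor $\frac12$ is the boundary entropy factor expected for a line which pins the spins [LF08, LL99]. The exponents $3$ and $8$ were predicted in [LF08].

**Theorem 3.3.** *For each $k\ge1$, one has $bN^{7/8}\theta_{k,N}\to t_k$, where $t_k$ is the unique positive solution of*
$$
\sum_{j\ge1}\arg\Big(1+\frac{\omega\,t_k^2}{E_j}\Big)=\Big(k-\frac12\Big)\pi .
$$
*The zeros of $Z$ are the points $\pm it_k$, and they are simple. As $k\to\infty$,*
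$$
\beta\cos(\pi/14)\,t_k^{8/7}=(k-\tfrac12)\pi+o(1).
$$

These statements concern fields of order $N^{-7/8}$. The following one covers all larger fields which tend to zero. In particular, it allows $N\to\infty$ to be taken first.

**Theorem 3.4.** *Let $\mathbb P$ be either $\mathbb P_N$ or $\mathbb P_\infty$, and set $B=\beta b^{8/7}\approx0.957$. If $h\to0^+$ and $Nh^{8/7}\to\infty$, then*
$$
\log\mathbb E[e^{hM_N}]\sim B\,Nh^{8/7},\qquad 
\frac{\mathbb E[M_Ne^{hM_N}]}{N\,\mathbb E[e^{hM_N}]}\sim\frac87B\,h^{1/7}.
$$
*If $u/N^{7/8}\to\infty$ and $u/N\to0$, then $\log\mathbb P(M_N\ge u)\sim-\gamma\, u^8/(b^8N^7)$.*

For $\mathbb P_\infty$, this is the critical isotherm of the planar Ising model with a field on one diagonal. The law of $X$ also appears in the planar model. Write $[z]$ for a vertex of $\mathbb Z^2$ closest to $z\in\mathbb C$.

**Theorem 3.5.** *For the critical Ising model on $\mathbb Z^2$, as $R\to\infty$,*
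$$
R^{1/8}\int_0^{2\pi}\sigma_{[Re^{i\theta}]}\,\frac{d\theta}{2\pi}\ \longrightarrow\ 2^{1/16}(\alpha A)^{1/2}\,X\qquad\text{in law.}
$$

## 4 Order-disorder operators and spin correlations

### 4.1 An exact formula

Write $\sigma_V=\prod_{x\in V}\sigma_x$. Its expectation vanishes when $|V|$ is odd. For $r\ne0$, set
$$
J(r)=-\tfrac12\log\Big(1-\frac1{4r^2}\Big),\qquad\text{so that}\quad 0<J(r)\le\frac1{6r^2}.
$$
The even correlations are the Boltzmann weights of a ferromagnet with couplings $J$. This is an exact instance of the correspondence between alternating charges and inverse-square chains [AYH70].

**Proposition 4.1.** *Let $V\subset\mathbb Z/N\mathbb Z$ have even cardinality. Let $\tau$ be an $N$-periodic sequence of signs with $\tau_{j-1}\ne\tau_j$ exactly when $j\in V$. Then*
$$
\mathbb E_N[\sigma_V]=e^{-\mathcal H(V)},\qquad \mathcal H(V)=\sum_{j=1}^N\sum_{r\ge1}J(r)\,\mathbf 1\{\tau_j\ne\tau_{j+r}\}. \tag{4.1}
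$$
*The same formula holds for $\mathbb E_\infty$ and finite even $V\subset\mathbb Z$, with $j$ running over $\mathbb Z$ and no periodicity.*

*Proof.* Consider the disorder operators $\mu_j=\prod_{1\le k<j}\sigma^x_k$ and the fermions $\chi_{2j-1}=\mu_j\sigma^z_j$, $\chi_{2j}=\mu_j\sigma^y_j$. They satisfy
$$
i\chi_{2j-1}\chi_{2j}=\sigma_j^x,\qquad i\chi_{2j}\chi_{2j+1}=\sigma^z_j\sigma^z_{j+1}.
$$
On flip-invariant vectors, $\mathbf H_N=-\sum_{a=1}^{2N}i\chi_a\chi_{a+1}$ with $\chi_{2N+1}=-\chi_1$. Put $s(r)=\sin(\pi r/N)$. Diagonalization by Fourier transform [LSM61, Pfe70] shows that the ground state obeys Wick's rule, and that for $a\neq a'$,
$$
\langle i\chi_a\chi_{a'}\rangle=\frac{\mathbf 1\{a'-a\text{ odd}\}}{N\,s((a'-a)/2)}.
$$

Let $V=\{x_1<\dots<x_{2n}\}\subset\{1,\dots,N\}$, and let $S$ be the union of the integer intervals $[x_{2i-1},x_{2i})$. Then $\sigma_V=\prod_{j\in S}i\chi_{2j}\chi_{2j+1}$. Wick's rule and Cauchy's determinant formula give
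$$
\mathbb E_N[\sigma_V]=\det\Big[\frac1{Ns(k-j+\frac12)}\Big]_{j,k\in S}=\big(Ns(\tfrac12)\big)^{-|S|}\prod_{\substack{j,k\in S\\ j<k}}e^{2J_N(k-j)},
$$
where
$$
e^{2J_N(r)}=\frac{s(r)^2}{s(r-\frac12)s(r+\frac12)}=\Big(1-\frac{s(1/2)^2}{s(r)^2}\Big)^{-1}.
$$
The identities $\prod_{r=1}^{N-1}s(r)=N2^{1-N}$ and $\prod_{r=1}^Ns(r-\frac12)=2^{1-N}$ show that $Ns(\frac12)=\exp\sum_{r=1}^{N-1}J_N(r)$. Hence
$$
\mathbb E_N[\sigma_V]=\exp\Big(-\sum_{j\in S,\ k\notin S}J_N(k-j)\Big), \tag{4.2}
$$
with $k$ running over the ring. The product expansion of the sine gives $J_N(r)=\sum_{m\in\mathbb Z}J(r+mN)$, which turns (4.2) into (4.1). Letting $N\to\infty$ proves the last claim. $\square$

We obtain the lattice form of the Kadanoff–Ceva formula. Write $C_N(r)=\mathbb E_N[\sigma_0\sigma_r]$.

**Corollary 4.2.** *For $N\le\infty$ and $1\le x_1<\dots<x_{2n}\le N$,*
$$
\mathbb E_N[\sigma_{x_1}\cdots\sigma_{x_{2n}}]=\prod_{j<k}C_N(x_k-x_j)^{(-1)^{j+k+1}}.
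$$

*Proof.* The sum in (4.2) equals $\mathcal E(\mathbf 1_S)$, where $\mathcal E(v)=\sum_{x<y}J_N(y-x)(v(x)-v(y))^2$. We have $\mathbf 1_S=\sum_j(-1)^j\mathbf 1_{[1,x_j)}$. Every quadratic form satisfies
$$
\mathcal E\Big(\sum_jc_jv_j\Big)=-\sum_{j<k}c_jc_k\,\mathcal E(v_j-v_k)\qquad\text{when }\sum_jc_j=0 .
$$
This proves the formula for finite $N$, and the case $N=\infty$ follows by taking the limit. $\square$

### 4.2 The two-point function on the ring

**Lemma 4.3.** *Define $\varepsilon_N(r)$ by*
$$
C_N(r)=A\Big(\frac N\pi\sin\frac{\pi r}N\Big)^{-1/4}e^{\varepsilon_N(r)},\qquad 1\le r\le N-1.
$$
*Then $\varepsilon_N(r)$ is uniformly bounded, and it tends to $0$ as $\min(r,N-r)\to\infty$.*

*Proof.* By (4.2), the second difference of $\log C_N$ at $r$ is $2J_N(r)$. For $2\le r\le N/2$, the second difference of $\varepsilon_N$ is therefore
$$
-\log\Big(1-\frac{s(1/2)^2}{s(r)^2}\Big)+\frac14\log\Big(1-\frac{s(1)^2}{s(r)^2}\Big).
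$$
Since $s(1)^2=4s(\frac12)^2-4s(\frac12)^4$, this is $O(r^{-4})$ uniformly in $N$.

We have $\varepsilon_N(r)=\varepsilon_N(N-r)$. Summing from the middle of the ring thus shows that the first differences are $O(r^{-3})$. Consequently,
$$
|\varepsilon_N(r)-\varepsilon_N(r_0)|\le Cr_0^{-2}\qquad\text{for } 1\le r_0\le r\le N/2.
$$
Taking $r_0=1$ gives the uniform bound. The convergence follows because $\lim_{r_0\to\infty}\lim_{N\to\infty}\varepsilon_N(r_0)=0$ by (2.1). $\square$

## 5 Coulomb gases on the circle

### 5.1 Definition

From now on, $g=1/8$ and $q=e^{i\pi g}$, so that $q^2=\omega$. A *configuration* $\xi$ of size $2n$ consists of angles $0<\theta_1<\dots<\theta_{2n}<2\pi$ and charges $\epsilon_j=\pm1$ with zero sum. Its weight is
$$
W(\xi)=\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{2g\epsilon_j\epsilon_k}.
$$
We integrate over configurations by summing over the charges and using the measure $\prod_jd\theta_j/2\pi$.

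Let $Q_n$ be the integral of $W$ over all configurations of size $2n$. Let $T_n$ be its integral over those with alternating charges, both alternating patterns being counted. With $Q_0=1$ and $T_0=2$, we set
$$
Q(z)=\sum_{n\ge0}Q_nz^n,\qquad T(z)=\sum_{n\ge0}T_nz^n .
$$

Let $\Delta$ denote the Vandermonde determinant. For positive charges at $u_1,\dots,u_n\in\mathbb C$ and negative charges at $v_1,\dots,v_n\in\mathbb C$, Cauchy's formula and the inequality $2g\le1$ give
$$
\Big|\frac{\Delta(u)\Delta(v)}{\prod_{j,k}(u_j-v_k)}\Big|^{2g}=\Big|\det\frac1{u_j-v_k}\Big|^{2g}\le\sum_{\pi\in\mathfrak S_n}\prod_j|u_j-v_{\pi(j)}|^{-2g}. \tag{5.1}
$$
Hence $T_n\le Q_n\le Q_1^n/n!$ for $n\ge1$, and both series are entire. We will also use
$$
|1-re^{i\theta}|\ge\sqrt r\,|1-e^{i\theta}|,\qquad 0<r\le1. \tag{5.2}
$$

### 5.2 The functional relation

The following relation appears in [FS95]. Our argument is an elementary form of the quantum group derivation of [BLZ99].

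**Proposition 5.1.** *For every $z\in\mathbb C$,*
$$
T\big((q-q^{-1})^2z\big)\,Q(z)=Q(q^2z)+Q(q^{-2}z).
$$

*Proof.* We first merge the two gases into one. For two configurations $\xi,\eta$ and $r<1$, set
$$
F_r(\xi,\eta)=\prod_{j\in\xi,\ k\in\eta}\big(1-re^{i(\theta_j-\theta_k)}\big)^{2g\epsilon_j\epsilon_k},
$$
with principal branches. If $\eta$ is rotated by an angle $\phi$, then $F_r$ is a power series in $re^{-i\phi}$ with constant term $1$. Since $W(\eta)$ is rotation invariant, inserting $F_r$ in the integral defining $T_mQ_l$ does not change its value.

Now let $r\to1$. Up to a power of $r$, the modulus of $W(\xi)W(\eta)F_r$ is the left-hand side of (5.1), with $\xi$ placed on the circle of radius $r$. By (5.2), dominated convergence applies. For $0<|\phi|<2\pi$, the argument of $1-e^{i\phi}$ is $(\phi-\pi\operatorname{sgn}\phi)/2$. The terms linear in the angles cancel because $\xi$ and $\eta$ are neutral. We obtain
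$$
W(\xi)W(\eta)F_1(\xi,\eta)=W(\xi\cup\eta)\;q^{-\sum_{j\in\xi,k\in\eta}\epsilon_j\epsilon_k\operatorname{sgn}(\theta_j-\theta_k)} .
$$

Fix the merged configuration, with charges $\epsilon_1,\dots,\epsilon_{2n}$ in increasing order of angle. Put $p_j=\epsilon_1+\dots+\epsilon_j$, so that $p_0=p_{2n}=0$. By antisymmetry, $k$ may run over all indices in the last exponent. Moreover,
$$
\epsilon_j\sum_k\epsilon_k\operatorname{sgn}(j-k)=(p_j-p_{j-1})(p_j+p_{j-1})=p_j^2-p_{j-1}^2 .
$$
Each index assigned to $\xi$ thus carries the factor $w_j=(q-q^{-1})q^{p_{j-1}^2-p_j^2}$. The sum over alternating neutral subsets $\xi$, with the empty set counted twice, equals $\operatorname{tr}(L_1\cdots L_{2n})$, where
$$
L_j=\begin{pmatrix}1&w_j\\0&1\end{pmatrix}\ \text{ if }\epsilon_j=1,\qquad L_j=\begin{pmatrix}1&0\\w_j&1\end{pmatrix}\ \text{ if }\epsilon_j=-1 .
$$

Consider the row vectors $\ell_p=(1,-q^{-2p})$. A direct computation gives $\ell_{p_{j-1}}L_j=\ell_{p_j}$ if $\epsilon_j=1$, and $\ell_{p_{j-1}}L_j=q^{-2}\ell_{p_j}$ if $\epsilon_j=-1$. Thus $q^{-2n}$ is an eigenvalue of $L_1\cdots L_{2n}$. This product has determinant $1$, so its trace is $q^{2n}+q^{-2n}$, whatever the charges. The coefficient of $z^n$ on the left-hand side is therefore $(q^{2n}+q^{-2n})Q_n$. $\square$

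### 5.3 Expansion in Jack polynomials

Set $w(x)=\Gamma(x+g)/\Gamma(x+1)$. For $m,n\ge0$, define
$$
d_{m,n}=\sum_{m\ge\lambda_1\ge\dots\ge\lambda_n\ge0}\ \prod_{j=1}^nw\big(\lambda_j+g(n-j)\big)^2,
$$
where the $\lambda_j$ are integers and $d_{m,0}=1$.

**Lemma 5.2** ([FLS95]). *As $m\to\infty$, the sequence $d_{m,n}$ increases to $\Gamma(g)^{2n}Q_n$.*

*Proof.* We use two properties of the Jack polynomials $P_\lambda$ in $n$ variables with parameter $1/g$ [Mac95, Section VI.10]. The first is the Cauchy identity
$$
\prod_{j,k}(1-x_jy_k)^{-g}=\sum_\lambda b_\lambda P_\lambda(x)P_\lambda(y).
$$
The second is that they are orthogonal on the torus for the weight $|\Delta|^{2g}$, with
$$
\frac{b_\lambda}{n!}\int|P_\lambda|^2|\Delta|^{2g}=\Gamma(g)^{-n}\prod_{j=1}^nw\big(\lambda_j+g(n-j)\big).
$$
All integrals are taken against the Haar probability measure. For $r<1$, it follows that
$$
\frac1{n!^2}\iint\frac{|\Delta(u)\Delta(v)|^{2g}}{\prod_{j,k}|1-ru_j\bar v_k|^{2g}}=\Gamma(g)^{-2n}\sum_\lambda r^{2|\lambda|}\prod_{j=1}^nw\big(\lambda_j+g(n-j)\big)^2 .
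$$
Let $r\to1$. The left-hand side tends to $Q_n$ by (5.2) and dominated convergence. Monotone convergence applies to the right-hand side. $\square$

### 5.4 Identification with the oscillator

The partial sums $d_{m,n}$ turn out to be the normalized coefficients of the regular solution of (2.3).

**Proposition 5.3.** *For every $E\in\mathbb C$,*
$$
D_*(E):=\lim_{r\to\infty}\frac{\psi(r,E)}{\psi(r,0)}=Q\Big(-\frac{\Gamma(g)^2}{128}E\Big).
$$
*Moreover, $|\psi(r,E)|\le D_*(-|E|)\,\psi(r,0)$ for all $r$.*

*Proof.* Put $x=r^{16}/256$, so that $x^g=r^2/2$, and put $\kappa=-E/128$. Equation (2.3) becomes
$$
(x\partial_x)^2\psi=(x+\kappa x^g)\psi .
$$
Separating the terms with $\lambda_1=m$ gives, for $n\ge1$ and with $d_{-1,n}=0$,
$$
d_{m,n}-d_{m-1,n}=\frac{\Gamma(m+gn)^2}{\Gamma(m+g(n-1)+1)^2}\,d_{m,n-1}.
$$
This recursion says exactly that the functions
$$
\psi_n(x)=\sum_{m\ge0}d_{m,n}\frac{x^{m+gn}}{\Gamma(m+gn+1)^2}
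$$
satisfy $\big((x\partial_x)^2-x\big)\psi_n=x^g\psi_{n-1}$. Also, $\psi_0=I_0(2\sqrt x)$ solves the homogeneous equation. Hence $\psi=\sum_n\kappa^n\psi_n$.

By Stirling's formula, for every fixed $c\ge0$,
$$
\sum_{m\ge0}\frac{x^{m+c}}{\Gamma(m+c+1)^2}\sim\frac{e^{2\sqrt x}}{2\sqrt\pi\,x^{1/4}},\qquad x\to\infty,
$$
and any fixed number of terms is negligible. Lemma 5.2 then gives $\psi_n/\psi_0\to\Gamma(g)^{2n}Q_n$.

It remains to sum over $n$. We have
$$
x\partial_x\big[\psi_0^2\,x\partial_x(\psi_n/\psi_0)\big]=x^g\psi_0\psi_{n-1}\ge0,
$$
and the bracket vanishes at $x=0$. Thus $\psi_n/\psi_0$ is nondecreasing, and it is bounded by its limit. This gives the stated bound, and dominated convergence concludes. $\square$

Proposition A.1 shows that $D_*=D$. Take $z=-\Gamma(g)^2E/128$ in Proposition 5.1. The reflection formula for $\Gamma$ gives $(q-q^{-1})^2z=E/\alpha$, and therefore
$$
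T(E/\alpha)\,D(E)=D(\omega E)+D(\bar\omega E). \tag{5.3}
$$

## 6 Derivation of the main theorems

### 6.1 Convergence of the magnetization

*Proof of Theorem 3.1.* We have
$$
\mathbb E_N[e^{hM_N}]=(\cosh h)^N\sum_{n\ge0}(\tanh h)^{2n}S_{n,N},\qquad S_{n,N}=\sum_{|V|=2n}\mathbb E_N[\sigma_V]. \tag{6.1}
$$
Fix $n$. To a set $V$ of size $2n$, associate alternating charges $\xi_V$ at the angles $2\pi x/N$, $x\in V$. By Corollary 4.2 and Lemma 4.3,
$$
\mathbb E_N[\sigma_V]=\big(A(2\pi/N)^{1/4}\big)^n\,W(\xi_V)\,\rho_N(V).
$$
Here $\rho_N(V)$ is bounded by a constant depending only on $n$, and it tends to $1$ when the angles converge to distinct points.

Since $4g<1$, inequality (5.1) shows that the Riemann sums of $W^2$ are bounded. The step functions associated with $W\rho_N$ are thus uniformly integrable, and
$$
\frac{S_{n,N}}{(bN^{7/8})^{2n}}\longrightarrow\frac{T_n}{2\alpha^n}.
$$

Now replace $h$ by $h/(bN^{7/8})$ in (6.1). The hyperbolic cosine factor tends to $1$ locally uniformly. Each Taylor coefficient in $h$ therefore converges to that of $\frac12T(h^2/\alpha)$. In particular the rescaled second moments are bounded, so the Laplace transforms are locally bounded by (2.2). They converge locally uniformly by Montel's theorem. Lévy's theorem gives the convergence in law, and (5.3) gives (3.1). $\square$

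*Proof of Theorem 3.5.* We use two facts on the planar model.

First, for distinct points, $R^{n/4}\,\mathbb E\big[\prod_{j\le 2n}\sigma_{[Rz_j]}\big]$ converges to a function $F(z_1,\dots,z_{2n})$ which is Möbius covariant with exponent $1/8$ at each point [CHI15, Dub11].

Second, the $2n$-point function is at most the sum over pairings of products of two-point functions [New75], and $\mathbb E[\sigma_x\sigma_y]\le C(1+|x-y|)^{-1/4}$.

For ordered points on the diagonal, Corollary 4.2 and (2.1) give
$$
F(z_1,\dots,z_{2n})=(2^{1/8}A)^n\prod_{j<k}|z_j-z_k|^{(-1)^{j+k}/4}.
$$
Both sides have the same covariance, so the formula also holds for cyclically ordered points on the unit circle. By the second fact and dominated convergence, the moment of order $2n$ of the circle average tends to $(2n)!\,(2^{1/8}A)^n\,T_n/2$. The odd moments vanish. These are the moments of $2^{1/16}(\alpha A)^{1/2}X$, and they determine its law. $\square$

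### 6.2 Tails and zeros

*Proof of Theorem 3.2.* We apply Proposition A.1 to the three determinants in (3.1). Its constant $a$ satisfies $2a\cos(3\pi/7)=\beta$, and
$$
e^{-3\pi i/7}-e^{-4\pi i/7}=2\cos\tfrac{3\pi}7,\qquad e^{-5\pi i/7}-e^{-4\pi i/7}=2\cos\tfrac{3\pi}7\;e^{-8\pi i/7}.
$$
As $h\to\infty$ with $\pi/4\le\arg h\le\pi/2$, we thus obtain, with principal branches,
$$
2Z(h)=e^{\beta h^{8/7}}(1+o(1))+e^{\beta(-h)^{8/7}}(1+o(1)).
$$
In this sector $\operatorname{Re}(-h)^{8/7}\le\operatorname{Re}h^{8/7}$, with strict inequality on the ray $\arg h=\pi/4$. Set
$$
G(h)=2Z(h)e^{-\beta h^{8/7}}.
$$
By the above and by conjugation, $G$ is bounded for $\pi/4\le|\arg h|\le\pi/2$, and it tends to $1$ along the rays $\arg h=\pm\pi/4$.

The function $Z$ is an entire quotient of entire functions of order at most $8/7$, so its order is at most $8/7<2$. The Phragmén–Lindelöf theorem therefore applies between the two rays. It shows that $G$ is bounded on the closed right half-plane, and that $G\to1$ uniformly in $|\arg h|\le\pi/4$. This proves the first claim.

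On the imaginary axis we get $|Z(it)|\le C\exp(-\beta\sin(\pi/14)|t|^{8/7})$. By Fourier inversion, $X$ has an entire density $f$.

For $x>0$, set $h_0=(7x/8\beta)^7=8\gamma x^7$ and $\Lambda=\beta h_0^{8/7}=7\gamma x^8$. Inversion along the line $\operatorname{Re}h=h_0$ gives
$$
f(x)=\frac{h_0}{4\pi}e^{-\gamma x^8}\int_{\mathbb R}G\big(h_0(1+iv)\big)e^{\Lambda\Phi(v)}dv,\qquad \Phi(v)=(1+iv)^{8/7}-1-\tfrac87iv .
$$
We have $\Phi(v)=-\frac4{49}v^2+O(v^3)$. Since $(\operatorname{Re}\Phi)'=-\frac87\operatorname{Im}(1+iv)^{1/7}$, we also have $\operatorname{Re}\Phi(v)\le-c\min(v^2,|v|^{8/7})$. By Laplace's method, the integral is equivalent to $(49\pi/4\Lambda)^{1/2}$. This gives the announced equivalent, and $f$ is even. $\square$

*Proof of Theorem 3.3.* By Hurwitz's theorem, all zeros of $Z$ are imaginary. For $t>0$, formula (3.1) reads
$$
Z(it)=\frac{|D(-\omega t^2)|}{D(-t^2)}\cos\Theta(t),\qquad \Theta(t)=\sum_j\arg\Big(1+\frac{\omega t^2}{E_j}\Big).
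$$
The prefactor is positive, $\Theta(0)=0$, and $\Theta'>0$ on $(0,\infty)$. Taking the logarithm in Proposition A.1 gives
$$
\Theta(t)=a\sin(\pi/7)\,t^{8/7}+o(1)=\beta\cos(\pi/14)\,t^{8/7}+o(1).
$$
This proves the statements on the zeros of $Z$. The convergence of the lattice zeros follows from Hurwitz's theorem again. $\square$

### 6.3 The critical isotherm

We cut the system into nearly independent blocks, each of which is described by Theorem 3.1.

*Proof of Theorem 3.4.* Write $P_N(h)=\log\mathbb E[e^{hM_N}]$. Write $P(h;U)$ for the same quantity when the field acts on a finite set $U$ instead. With $t=\tanh h$, Proposition 4.1 gives
$$
P(h;U)=|U|\log\cosh h+\log\sum_{V\subset U,\ |V|\text{ even}}t^{|V|}e^{-\mathcal H(V)} .
$$
As a function of nonnegative site-dependent fields, the logarithm of the Laplace transform is convex. It is also nondecreasing in each field, since all correlations are nonnegative.

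**Step 1: decoupling.** Fix integers $\ell,R\ge1$ and put $L=\ell+R$. Let $\mathcal H_R$ be obtained from $\mathcal H$ by keeping only the terms with $r\le R$. On the line, $\mathcal H_R(V)$ is finite for sets $V$ of either parity. For even $V\subset\{1,\dots,N\}$, at most $2N$ pairs at a given distance disagree. Hence, in both geometries,
$$
0\le\mathcal H(V)-\mathcal H_R(V)\le N/R .
$$

Let $Y$ and $Y'$ be the sums of $t^{|V|}e^{-\mathcal H_R(V)}$, computed on the line, over the even and odd subsets of $\{1,\dots,\ell\}$ respectively. The ratio $(Y-Y')/(Y+Y')$ is the correlation of $\tau_0$ and $\tau_\ell$ in a finite ferromagnet. It is nonnegative by Griffiths' first inequality, so $Y'\le Y$.

Let $U$ consist of $k$ blocks of $\ell$ sites, separated by gaps of at least $R$ sites. No term of $\mathcal H_R$ involves two blocks. The truncated sum over even $V\subset U$ therefore equals
$$
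\tfrac12\big[(Y+Y')^k+(Y-Y')^k\big],
$$
which lies between $Y^k$ and $(2Y)^k$. We get
$$
k\log Y-N/R\le P(h;U)\le k\log(2Y)+kLh^2, \tag{6.2}
$$
where the lower bound assumes $U\subset\{1,\dots,N\}$.

**Step 2: return to a uniform field.** Take $k=\lfloor N/L\rfloor$. By monotonicity,
$$
P_N(h)\ge k\log Y-N/R. \tag{6.3}
$$
On the ring, average the field $h\mathbf 1_U$ over all rotations. Convexity gives $P_N(hk\ell/N)\le P(h;U)$. On the line, take $k+2$ blocks with period $L$ and average over $L$ consecutive translations. The averaged field equals $h\ell/L$ on at least $N$ consecutive sites. In both cases, (6.2) yields
$$
P_N(hk\ell/N)\le(k+2)\big(\log(2Y)+Lh^2\big). \tag{6.4}
$$

**Step 3: evaluation of $Y$.** Fix a large $K$, and choose $L=\lfloor K^2h^{-8/7}\rfloor$ and $R=\lfloor Kh^{-8/7}\rfloor$. We apply (6.2) and the two comparisons of Step 2 to the ring of length $L$, with one block. This gives
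$$
\log\mathbb E_L\big[e^{(h\ell/L)M_L}\big]-\log2-Lh^2\le\log Y\le\log\mathbb E_L\big[e^{hM_L}\big]+L/R .
$$
As $h\to0$, Theorem 3.1 shows that the two expectations converge to $Z((1-K^{-1})bK^{7/4})$ and $Z(bK^{7/4})$. By Theorem 3.2, for $h$ small enough depending on $K$,
$$
\log Y=BK^2+O(K),
$$
with an absolute implied constant.

We insert this in (6.3) and (6.4). When $h$ is small and $Nh^{8/7}$ is large, we find
$$
P_N(h)\ge\big(B-O(K^{-1})\big)Nh^{8/7},\qquad P_N\big((1-2K^{-1})h\big)\le\big(B+O(K^{-1})\big)Nh^{8/7}.
$$
Since $K$ is arbitrary, $P_N(h)\sim BNh^{8/7}$.

**Step 4: consequences.** The convex functions $\lambda\mapsto P_N(\lambda h)/(Nh^{8/7})$ converge to $B|\lambda|^{8/7}$. Their derivatives at $\lambda=1$ therefore converge to $8B/7$, which is the second claim.

For the last claim, take $h=(u/N)^7$. Then $Nh^{8/7}=hu=u^8/N^7$. The Gärtner–Ellis theorem shows that $M_N/u$ satisfies a large deviation principle at this speed, with rate function
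$$
\sup_\lambda\big(\lambda y-B|\lambda|^{8/7}\big)=\gamma\, y^8/b^8 .
$$
Evaluating at $y=1$ concludes the proof. $\square$

## A Asymptotics of the spectral determinant

We use the Liouville–Green method [Olv74, Chapter 6]. Set
$$
a=\int_0^\infty\big(\sqrt{1+r^{14}}-r^7\big)dr=\frac{\Gamma(1/14)\Gamma(-4/7)}{14\,\Gamma(-1/2)}=\frac{\beta}{2\sin(\pi/14)} .
$$

**Proposition A.1.** *The function $D_*$ of Proposition 5.3 has order $4/7$ and equals $D$. For every $\delta>0$, uniformly as $s\to\infty$ with $|\arg s|\le\pi-\delta$,*
$$
D(-s)=8^{-1/2}\,e^{as^{4/7}}(1+o(1)).
$$

*Proof.* **Decaying solutions.** With $r=e^t$ and $s=-E$, equation (2.3) reads $\partial_t^2\psi=p\,\psi$, where $p=e^{16t}+se^{2t}$. Consider a right half-line on which $p\notin(-\infty,0]$, and let $\xi$ be a primitive of $\sqrt p$. Then $\varphi=p^{-1/4}e^{-\xi}v$ is a solution provided that
$$
v(t)=1-\frac12\int_t^\infty\big(1-e^{2(\xi(t)-\xi(t'))}\big)\,\big[p^{-1/4}(p^{-1/4})''\,v\big](t')\,dt'. \tag{A.1}
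$$
The kernel is $O(|p(t')|^{-1/2})$, so this Volterra equation is solved by iteration, and $v\to1$ at infinity. For every $E$, there is thus a solution $\varphi_E\sim r^{-4}e^{-r^8/8}$.

Write $\mathcal W[\varphi,\psi]=r(\varphi\,\partial_r\psi-\psi\,\partial_r\varphi)$. Suppose that $\mathcal W[\varphi_{E'},\psi(\cdot,E)]$ has a limit $w$ at infinity. Integrating $\partial_r(\psi/\varphi_{E'})=\mathcal W/(r\varphi_{E'}^2)$ gives
$$
\psi(r,E)=(w/2+o(1))\,r^{-4}e^{r^8/8}.
$$
Since $\psi(r,0)\sim\frac2{\sqrt\pi}r^{-4}e^{r^8/8}$, we obtain
$$
w=\frac4{\sqrt\pi}D_*(E). \tag{A.2}
$$
This applies in particular when $E'=E$, because the Wronskian is then constant.

**Large $s$.** Let $s=|s|e^{i\phi}$ with $|\phi|\le\pi-\delta$. Choose
$$
\xi(t)=\int_{-\infty}^t\sqrt p=\frac{r^8}8+as^{4/7}+o(1)\qquad(r\to\infty).
$$
Then $\varphi=e^{-as^{4/7}}\varphi_E$.

Translating $t$ turns the potential into $p=e^{i\phi}e^{2t}+\varepsilon e^{16t}$, with $\varepsilon=|s|^{-8}$. Uniformly in $\varepsilon\in[0,1]$ and in $\phi$, we have $|p|\ge ce^{2t}$ and $|p'|+|p''|\le C|p|$. The kernel of (A.1) is therefore bounded by $Ce^{-t'}$.

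By dominated convergence, $\varphi$ and $\partial_t\varphi$ at $t=0$ are continuous in $(\varepsilon,\phi)$, up to $\varepsilon=0$. The same holds for the regular solution. At $\varepsilon=0$, the two solutions are $\sqrt{2/\pi}\,K_0(y)$ and $I_0(y)$, with $y=e^{t+i\phi/2}$. Their Wronskian is $\sqrt{2/\pi}$. By (A.2),
$$
\frac4{\sqrt\pi}\,e^{-as^{4/7}}D_*(-s)\longrightarrow\sqrt{2/\pi}
$$
uniformly in $\phi$. This is the stated asymptotic for $D_*$. Since $|D_*(E)|\le D_*(-|E|)$, the order of $D_*$ is $4/7$.

**Zeros.** By (A.2), $D_*(E)=0$ exactly when $\psi(\cdot,E)$ is a multiple of $\varphi_E$. Otherwise $\psi(\cdot,E)$ grows and is not square integrable. The zeros of $D_*$ are therefore the eigenvalues $E_k$.

Green's identity and (A.2) give
$$
\frac4{\sqrt\pi}D_*(E)=(E_k-E)\int_0^\infty\varphi_{E_k}(r)\,\psi(r,E)\,r\,dr .
$$
By the bound in Proposition 5.3, the integrand is $O(r^{-7})$ at infinity, locally uniformly in $E$. At $E=E_k$, the integral is a nonzero multiple of $\int\psi(r,E_k)^2\,r\,dr>0$. Each zero is thus simple.

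Finally, $D_*(0)=1$ and the order of $D_*$ is less than $1$. Hadamard's theorem gives $D_*=D$. $\square$
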